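\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand{\0}{{\boldsymbol{0}}}
\newcommand{\1}{{\boldsymbol{1}}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ber}{\operatorname{Ber}}
\newcommand{\Duf}{\operatorname{Duf}}
\newcommand{\Gor}{\operatorname{Gor}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\ch}{\operatorname{ch}}
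\newcommand{\str}{\operatorname{str}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CI}{{\mathcal I}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CZ}{{\mathcal Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\bu}{{\mathbf u}}

\begin{document}

\title[Gorelik elements and the ghost centre]{Gorelik elements and a Duflo isomorphism\\ for the ghost centre}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under a unimodularity assumption, Duflo and Petracci expressed the
Gorelik element of a Lie superalgebra through the Jacobian of an
exponential map. We extend their Jacobian formula to a monodromy map
in two variables. We deduce a formula for all the elements of the
ghost centre and for all their products, valid for every finite
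dimensional Lie superalgebra. We also construct Gorelik elements
without unimodularity, in the ring of fractions, and show that their
annihilator is the unique minimal prime ideal of the enveloping
algebra. In particular, Bell's sufficient condition for primeness is
necessary.
\end{abstract}

\maketitle
{\scriptsize \tableofcontents}

\section*{Introduction.}

Duflo and Petracci \cite{DP} studied a closed expression for one
distinguished element of Gorelik's anticentre. Our subject is the
whole anticentre, together with its multiplication. Let $\g$ be a
finite dimensional Lie superalgebra over a field $\K$ of
characteristic $0$. Let $\sigma$ be an involution of $\g$, with
eigenspaces $\h$ and $\q$ for the eigenvalues $1$ and $-1$. Suppose
that $\q$ is purely odd, with basis $e_1,\dots,e_q$, and put
$d=e_1\cdots e_q\in S(\q)$. The main example is $\h=\g_\0$,
$\q=\g_\1$. The \emph{anticentre} $\CA\subset U(\g)$ is the space of
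invariants of the twisted adjoint action of \cite{ABF},
$$
\ad'(a)(u)=au-\pm\, u\,\sigma(a).
$$
It is a module over the centre $\CZ$, and $\CA\CA\subset\CZ$. The
algebra $\CZ+\CA$ is the \emph{ghost centre}.

In the main example, and under the unimodularity condition
\begin{equation}\label{eq:unim}
\str_\q(\ad a)=0\quad\text{for } a\in\h,
\end{equation}
Gorelik \cite{Go} constructed a linear bijection from the centre of
$U(\h)$ onto $\CA$. The image of $1$ is the \emph{Gorelik element}.
Let $\beta:S(\g)\to U(\g)$ be the symmetrization. We regard the
elements of a symmetric algebra as distributions supported at $0$, so
that they can be multiplied by formal functions. It is shown in
\cite{DP} that the Gorelik element is
\begin{equation}\label{eq:DP}
\beta(J_2d),\quad\text{where}\quad
J_c(y)=\Ber_\q\left(\frac{\sh(\ad y/c)}{\ad y/c}\right),\ y\in\q,
\end{equation}
and that $J_1$ is the Jacobian of the exponential map $\q\to G/H$.

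The multiplication in the ghost centre has been determined for
particular families by means of the Harish-Chandra projection: see
\cite{Go} for the basic classical superalgebras, and \cite{Sh,RSSS}
for other automorphisms and for supersymmetric spaces. We know of no
earlier formula which covers an arbitrary $\g$.

\medskip
\noindent{\bf Formula for the ghost centre.} We do not assume
(\ref{eq:unim}). For an $\h$-module $M$, put
$$
M^\natural=\{m\in M:\ am=\str_\q(\ad a)\,m\ \text{ for } a\in\h\}.
$$
We introduce the element $\bu=2^{-q}\beta(J_1d)$ of $U(\g)$, and the
following formal functions of $v\in\g$ and of $x\in\h$:
$$
j(v)=\Ber_\g\left(\frac{\sh(\ad v/2)}{\ad v/2}\right),\qquad
k(x)=\Ber_\h\left(\frac{\sh(\ad x/2)}{\ad x/2}\right)^{\frac12}
\Ber_\q\big(\ch(\ad x/2)\big)^{\frac12}.
$$
For $P\in S(\g)^\g$ and $p\in S(\h)^\natural$, we define
$$
\Duf(P)=\beta(j^{1/2}P),\qquad \Gor(p)=\ad'(\bu)\big(\beta(kp)\big).
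$$
The first map is Duflo's bijection $S(\g)^\g\to\CZ$. We write $P_\h$
for the image of $P$ in $S(\h)=S(\g)/S(\g)\q$.

\begin{theorem}\label{thm:ghost}
The map $\Gor$ is a bijection from $S(\h)^\natural$ onto $\CA$. For
$p,p_1,p_2\in S(\h)^\natural$ and $P\in S(\g)^\g$, we have
\begin{align}
\Gor(p)\Duf(P)&=\Gor(p\,P_\h),\label{eq:one}\\
\Gor(p_1)\Gor(p_2)&=\Duf\big(\ad(\bu)(p_1\,d\,p_2)\big).\label{eq:two}
\end{align}
\end{theorem}

The first assertion follows easily from \cite{Go,DP}; the new points
are the factor $k$ and the two product formulas. Condition
(\ref{eq:unim}) says that $1\in S(\h)^\natural$, and then $\Gor(1)$ is
the element (\ref{eq:DP}). For $\q=0$, formula (\ref{eq:one}) is
Duflo's theorem \cite{Du}, extended to superalgebras by Kontsevich
\cite{Ko}. Thus the theorem gives every product in the ghost centre.

\begin{example}
Let $\g=\mathfrak{gl}(1|1)$, with $[e_1,e_2]=C$, $[N,e_1]=e_1$ and
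$[N,e_2]=-e_2$. Let $T$ be the element (\ref{eq:DP}). Consider the
two-dimensional module on which $C=c\neq0$ and $N$ has the eigenvalues
$n\pm\frac12$. For a polynomial $z$, the element $\ad'(\bu)z(N,C)$
acts as $\frac12\big(z(n+\frac12,c)+z(n-\frac12,c)\big)T$. The factor
$k(tN+sC)=1/\ch(t/2)$ undoes this average, so that $\Gor(p)$ acts as
$p(n,c)\,T$.
\end{example}

\medskip
\noindent{\bf Occurrence of a monodromy map.} Theorem \ref{thm:ghost}
also comes from a Jacobian. Let $\g=\h\oplus\q$ be a complex symmetric
pair, with $\q$ now of any parity, and let $G$ and $H$ be the formal
groups of $\g$ and $\h$. For $x\in\h$ and $v=v_\h+v_\q\in\g$, let
$m(x,v)\in G$ be the monodromy around $z=1$ of the solution,
normalized at $z=0$, of
\begin{equation}\label{eq:ode}
2\pi i\,\frac{d\phi}{dz}
=\left(\frac{2x}{z}+\frac{v}{z-1}+\frac{\sigma v}{z+1}\right)\phi .
\end{equation}
Put
\begin{align*}
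\gamma^\pm(v)&=\Ber_\g\Gamma\Big(1\pm\frac{\ad v}{2\pi i}\Big)^{-1},\\
\kappa^\pm(x)&=\Ber_\h\Gamma\Big(1\pm\frac{\ad x}{2\pi i}\Big)^{-1}\,
\Ber_\q\left(\sqrt\pi\;\Gamma\Big(\frac12\pm\frac{\ad x}{2\pi i}\Big)^{-1}\right).
\end{align*}
Euler's reflection formula gives $\gamma^+\gamma^-=j$ and
$\kappa^+\kappa^-=k^2$.

\begin{theorem}\label{thm:jac}
The Jacobian of $v\mapsto m(x,v)$ is
\begin{equation}\label{eq:jac}
\Ber_\g\big(m^{-1}\partial_vm\big)
=e^{-\frac12\str_\g(\ad v)}\;\gamma^+(v)\;
\frac{\kappa^-(x+v_\h)}{\kappa^-(x)} .
\end{equation}
\end{theorem}

The Jacobian formula of \cite{DP} for $G/H$ is the restriction of
(\ref{eq:jac}) to $x=0$, $v_\h=0$; see remark \ref{rem:DP}.

\medskip
\noindent{\bf Gorelik elements and the nilradical.} Take $\h=\g_\0$.
When (\ref{eq:unim}) fails, $\CA$ may be zero \cite{Go}. We therefore
pass to the ring $Q$ obtained from $U(\g)$ by inverting the nonzero
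elements of $U(\g_\0)$. Let $r$ be the rank of the matrix
$([e_i,e_l])_{i,l}$ over the field of fractions of $S(\g_\0)$.

\begin{theorem}\label{thm:nil}
Let $\g=\g_\0\oplus\g_\1$ be any finite dimensional Lie superalgebra
over $\K$.
\begin{enumerate}
\item[i)] There are a character $\chi$ of $\g$ and a homogeneous
element $T\neq0$ of $Q$ such that $\ad'(a)T=\chi(a)T$ for $a\in\g$.
\item[ii)] For every such $T$, the annihilator
$\CN=\{u\in U(\g):uT=0\}$ is a nilpotent prime ideal. Hence it is the
unique minimal prime ideal of $U(\g)$.
\item[iii)] The $U(\g_\0)$-module $U(\g)/\CN$ has rank $2^r$. Moreover
$\CN^{q-r}\neq0$ and $\CN^{q-r+1}=0$.
\end{enumerate}
\end{theorem}

Bell \cite{Be} proved that $U(\g)$ is prime if $r=q$. Theorem
\ref{thm:nil} gives the converse: if $r<q$, then $U(\g)$ is not even
semiprime. The uniqueness of the minimal prime was proved by Kirkman
and Kuzmanovich \cite{KK} for nilpotent and for classical simple
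superalgebras. To our knowledge both questions were open in general.

\medskip
\noindent{\bf Origin of the methods.} To deduce an identity between
convolutions from a change of variables along the orbits is the method
of Kashiwara and Vergne \cite{KV}; see also \cite{AM}. For $\q=0$, the
appearance of Gamma functions in the Jacobian was found by Alekseev,
Enriquez and Torossian \cite{AET}, by means of associators. Equation
(\ref{eq:ode}) is the one which defines Enriquez's cyclotomic
associator of level $2$ \cite{En}. We compute the Jacobian directly,
as a Berezinian of periods; determinants of this kind were evaluated
by Varchenko \cite{Va} and Terasoma \cite{Te}. The proof of theorem
\ref{thm:nil} uses Kontsevich's formality theorem \cite{Ko,CF}, a
semi-invariant of Dixmier, Duflo and Vergne \cite{DDV}, and Bell's
filtration. It does not use theorems \ref{thm:ghost} and
\ref{thm:jac}.

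\medskip
\noindent{\bf Standing hypotheses.} Lie superalgebras are finite
dimensional over a field of characteristic $0$. We consider neither
the more general base rings of \cite{DP}, nor the automorphisms of
order greater than $2$ which enter the full ghost centre of \cite{Sh}.

\section{Invariant distributions on formal superspaces.}

\subsection{Notations.}
A sign $\pm$ which is not a superscript, and is not in the definitions
of $\gamma^\pm$ and $\kappa^\pm$, is given by the rule of signs.
Formal supermanifolds have a base point, called the origin. Maps
preserve it and distributions are supported there. We compute with
points whose coordinates lie in the maximal ideal $\mathfrak m$ of a
finite dimensional local commutative superalgebra $R$. A \emph{volume
form} is a basis of the dualizing module.

The distributions on a vector superspace $V$ and on $G$ form the
spaces $S(V)$ and $U(\g)$. Their products are the direct images by
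addition and by multiplication, and $\beta=\exp_*$. The actions $\ad$
and $\ad'$ come from the conjugation $g'\mapsto gg'g^{-1}$ and from
the \emph{twisted conjugation} $g'\mapsto gg'\sigma(g)^{-1}$.

We write $\lambda(a)=\str_\g(\ad a)$. This character vanishes on $\q$.
If $\lambda=0$, the left invariant volume form $dg$ of $G$ is also
right invariant, and the Jacobian of $\exp:\g\to G$ is $j$.

\subsection{Moving points along their orbits.}
Let $G$ act on a formal supermanifold $N$, preserving a volume form
$\nu$. Let $\rho:\g\to TN$ be the infinitesimal action. The next lemma
is an integrated form of the argument of \cite{KV}.

\begin{lemma}\label{lem:move}
Let $g:N\to G$ be a map, and put $\Psi(n)=g(n)\,n$ and
$\theta=g^{-1}dg$. Suppose that the differential of $\Psi$ at the
origin is unipotent. Then
\begin{equation}\label{eq:move}
\Psi^*\nu/\nu=\Ber_\g(1+\theta\rho),
\end{equation}
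and every $\g$-invariant distribution $\mu$ satisfies
$\Psi_*\big((\Psi^*\nu/\nu)\,\mu\big)=\mu$.
\end{lemma}

\begin{proof}
We have $d\Psi=g_*\circ(1+\rho\theta)$. Thus $\rho\theta$ and
$\theta\rho$ are nilpotent at the origin. Since $g_*$ preserves $\nu$,
formula (\ref{eq:move}) follows from
$\Ber(1+\rho\theta)=\exp\str\log(1+\rho\theta)=\Ber(1+\theta\rho)$.

Put $g_t=\exp(t\log g)$, and define $\Psi_t$ and $\theta_t$
accordingly. At the origin $\theta_t=t\theta$, so $1+\theta_t\rho$ is
invertible, and all the Taylor coefficients below are polynomials in
$t$. We have
$$
\partial_t\Psi_t=d\Psi_t(\eta_t),\qquad
\eta_t=\rho\big((1+\theta_t\rho)^{-1}\log g\big).
$$
For functions $f,\psi$ and $a\in\g$, the Lie derivative satisfies
$\CL(f\rho(a))(\psi\nu)=\pm\rho(a)(f\psi)\,\nu$. Hence $\mu$ vanishes
on every function $\CL(\eta_t)(\psi\nu)/\nu$. For any function
$\varphi$ we obtain
$$
\frac{d}{dt}\big\langle\mu,\Psi_t^*(\varphi\nu)/\nu\big\rangle
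=\big\langle\mu,\CL(\eta_t)(\Psi_t^*(\varphi\nu))/\nu\big\rangle=0 .
$$
It remains to compare $t=0$ with $t=1$.
\end{proof}

Applying the lemma to $\Psi_2\Psi_1^{-1}$, we get the following.

\begin{corollary}\label{cor:move}
Let $\Psi_1,\Psi_2:N'\to N$ have the same invertible differential at
the origin, and suppose that $\Psi_2=g\cdot\Psi_1$ for a map
$g:N'\to G$. If $\mu=\Psi_{1*}\mu'$ is $\g$-invariant, then
$\mu=\Psi_{2*}\big((\Psi_2^*\nu/\Psi_1^*\nu)\,\mu'\big)$.
\end{corollary}

\subsection{Integration over $G/H$.}
In this subsection $\q$ is purely odd. We use the following result of
\cite[\S\S 3.6 and 4.3]{DP}: \emph{if $\omega$ is a basis of the line
on which $\h$ acts by $\str_\q\circ\ad$, then
$\beta(J_1d)\otimes\omega$ is a $\g$-invariant vector of the induced
module.}

\begin{proposition}\label{prop:ind}
For every $\h$-module $M$, the map $m\mapsto\bu\otimes m$ is a
bijection from $M^\natural$ onto $(U(\g)\otimes_\h M)^\g$. In
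particular, $\bu M^\natural\subset M^\g$ for every $\g$-module $M$.
\end{proposition}

\begin{proof}
The map is well defined by the result just quoted. Filter the induced
module by the degree in $\q$; the graded module is $S(\q)\otimes M$.
The leading term of $\bu\otimes m$ is $2^{-q}d\otimes m$, so the map
is injective. The leading term of a nonzero invariant is
$\h$-invariant and is killed by multiplication by $\q$. So it is
$d\otimes m$ with $m\in M^\natural$. Subtracting $2^q\bu\otimes m$
leaves an invariant of degree less than $q$, which must be $0$.
\end{proof}

\begin{lemma}\label{lem:average}
Suppose that $\lambda=0$. Let $V$ be a finite dimensional $\h$-module
such that $\str_V+\str_\q=0$ on $\h$, and let $G$ act on a formal
supermanifold $N$. Let $f:V\to N$ and $b:V\to G$ be $H$-equivariant,
where $H$ acts on $G$ by conjugation. Then
$$
\bu\,(b\cdot f)_*w=\bu\,f_*w\quad\text{for } w\in S(V)^\natural.
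$$
\end{lemma}

\begin{proof}
The distributions on $G\times_HV$ form the module
$U(\g)\otimes_\h S(V)$, and $\bu\otimes w$ is invariant. The
hypothesis on $V$ says that the constant volume form of $\q\oplus V$
is $H$-invariant. Therefore $G\times_HV$ has a $G$-invariant volume
form $\nu$.

The map $\Psi[g',v]=[g'b(v),v]$ is well defined, and its differential
at the origin is unipotent. It has the form of lemma \ref{lem:move},
with $g[g',v]=g'b(v)g'^{-1}$. This map $g$ is $G$-equivariant, so that
$1+\theta\rho=\Ad(g^{-1})$. Since $\lambda=0$, we get $\Psi^*\nu=\nu$,
and hence $\Psi_*(\bu\otimes w)=\bu\otimes w$. Now take direct images
by the $G$-map $[g',v]\mapsto g'f(v)$.
\end{proof}

\section{The Jacobian of the monodromy map.}\label{sec:mono}

In this section $\K=\CC$, and the symmetric pair is arbitrary.

\subsection{A Berezinian of periods.}
Let $\ell$ be the path which leaves $0$ along $(0,1)$, turns once
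counterclockwise around $1$, and returns to $0$ along $(0,1)$. Let $E$
be a finite dimensional superspace. Let $A,B\in(\End(E)\otimes R)_\0$.
We suppose that, modulo $\mathfrak m$, we have $B=0$ and the
eigenvalues of $A$ belong to $\{0,\frac12\}$.

\begin{lemma}\label{lem:beta}
Let $\Xi$ be an even invertible solution of
$$
\Xi'(w)=-\Xi(w)\Big(\frac Aw+\frac B{w-1}\Big)
$$
on $(0,1)$. Suppose that $\Ber\Xi=w^{-\str A}(1-w)^{-\str B}$, and
that $\Xi=O(w^{-\alpha})$ at $0$ for some $\alpha<1$. Continue $\Xi$
along $\ell$. Then
$$
\Ber\left(\frac1{2\pi i}\int_\ell\frac{\Xi(w)\,dw}{w-1}\right)
=e^{-\pi i\str B}\,
\frac{\Ber\Gamma(1-A)}{\Ber\Gamma(1+B)\,\Ber\Gamma(1-A-B)} .
$$
\end{lemma}

\begin{proof}
For $s\in\N$, put $\Pi_s=\frac1{2\pi i}\int_\ell w^s\,\Xi\,dw/(w-1)$.
Modulo $\mathfrak m$ this is the residue $\Xi(1)$, so $\Pi_s$ is
invertible. For $s\geq1$, the relation $\int_\ell d(w^s\Xi)=0$ reads
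$\Pi_s(s-A-B)=\Pi_{s-1}(s-A)$. Therefore
\begin{equation}\label{eq:rec}
\Ber\Pi_0=\Ber\Pi_s\ \prod_{n=1}^s\frac{\Ber(n-A-B)}{\Ber(n-A)} .
\end{equation}
By Gauss's formula $s^A\prod_{n\leq s}(1-A/n)\to\Gamma(1-A)^{-1}$,
and likewise for $A+B$. So the product in (\ref{eq:rec}), multiplied
by $s^{\str B}$, tends to $\Ber\Gamma(1-A)/\Ber\Gamma(1-A-B)$.

Since $B$ is nilpotent, we can write $\Xi=C(1-w)^{-B}h(w)$, with $C$
constant, $h$ holomorphic for $|w-1|<1$, and $h(1)=1$. The hypothesis
on $\Ber\Xi$ gives $\Ber C=1$. Euler's beta integral gives
$$
\frac1{2\pi i}\int_\ell\frac{w^s(1-w)^{-B}\,dw}{w-1}
=\frac{e^{-\pi iB}\,\Gamma(s+1)}{\Gamma(1+B)\,\Gamma(s+1-B)} .
$$
The contribution of $h-1$ to $\Pi_s$ reduces to an integral over
$(0,1)$, whose integrand is bounded by a constant multiple of
$w^{s-1}(1-w)^{-1/2}$. It is therefore $O(s^{-1/2})$. As $s^{-B}$ is a
polynomial in $\log s$, it follows that
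$\Pi_s\,s^{-B}\to Ce^{-\pi iB}\Gamma(1+B)^{-1}$. We conclude by
letting $s\to\infty$ in (\ref{eq:rec}).
\end{proof}

\subsection{The monodromy map of a symmetric pair.}
Let $x$ and $v$ be $R$-points of $\h$ and $\g$, and put $X=x/2\pi i$,
$V=v/2\pi i$. Then (\ref{eq:ode}) is a Fuchsian equation in the
unipotent complex Lie group $G(R)$. It has unique solutions of the
form
$$
\phi=f_0(z)\,z^{2X},\qquad \phi_1=f_1(z)(1-z)^{V},\qquad
\phi_\infty=f_\infty(z)\,z^{2(X+V_\h)},
$$
where $f_0,f_1,f_\infty$ are holomorphic and equal to $1$ at
$0,1,\infty$ respectively. We continue $\phi$ and $\phi_\infty$ to the
closed upper half plane deprived of $0,1,-1$, with
$0\leq\arg z\leq\pi$. After a counterclockwise turn around $1$,
starting from $(0,1)$, the solution $\phi$ becomes $\phi\,m$. This
defines $m=m(x,v)$.

\begin{proposition}\label{prop:mono}
There are $H$-equivariant maps $a,b:\h\times\g\to G$ such that
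\begin{equation}\label{eq:conj}
m(x,v)=a\,e^v a^{-1},\qquad
e^x\,m(x,v)=b\,e^{x+v_\h}\,\sigma(b)^{-1}.
\end{equation}
In particular, the linear part of $m(x,v)$ is $v$.
\end{proposition}

\begin{proof}
The first equality holds with $a=\phi^{-1}\phi_1$. The equation is
preserved by $\phi(z)\mapsto\sigma(\phi(-z))$. By uniqueness,
$f_0(-z)=\sigma f_0(z)$ and $f_\infty(-z)=\sigma f_\infty(z)$. Thus
$$
\sigma\phi(-z)=\phi(z)e^x\quad(0<z<1),\qquad
\sigma\phi_\infty(-z)=\phi_\infty(z)e^{x+v_\h}\quad(z>1).
$$
By the first relation, the continuation of $\phi$ through $(0,1)$ to
the lower half plane is $\sigma(\phi(-z))e^{-x}$. Put
$g=\phi^{-1}\phi_\infty$. By the second relation, this continuation
equals $\phi(z)\,g\,e^{x+v_\h}\sigma(g)^{-1}e^{-x}$ for $z>1$. Hence
$m=g\,e^{x+v_\h}\sigma(g)^{-1}e^{-x}$, and we take $b=e^xg$.

These constructions are natural in $R$ and commute with conjugation by
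$H(R)$. So they define $H$-equivariant formal maps.
\end{proof}

\subsection{Computation of the Jacobians.}

\begin{proof}[Proof of theorem \ref{thm:jac}]
Let $\delta v$ be an infinitesimal variation of $v$. In the variable
$w=z^2$, equation (\ref{eq:ode}) becomes
$$
\frac{d\phi}{dw}
=\left(\frac Xw+\frac{V_\h+w^{-1/2}V_\q}{w-1}\right)\phi .
$$
Let $\pi_\h$ and $\pi_\q$ be the two projections of $\g$, and put
$\epsilon=\frac12\pi_\q$ and $\Xi=\Ad(\phi^{-1})\,w^{-\epsilon}$. Then
$$
\frac d{dw}\big(\phi^{-1}\delta\phi\big)
=\frac1{2\pi i}\,\frac{\Xi(w)\,\delta v}{w-1}.
$$
At the beginning of $\ell$, the function
$\phi^{-1}\delta\phi=\Ad(z^{-2X})(f_0^{-1}\delta f_0)$ tends to $0$.
At the end of $\ell$, where $\phi$ has become $\phi\,m$, it tends to
$m^{-1}\delta m$. Therefore
$$
m^{-1}\partial_vm=\frac1{2\pi i}\int_\ell\frac{\Xi(w)\,dw}{w-1}.
$$
We have
$w^\epsilon\ad(w^{-1/2}V_\q)\,w^{-\epsilon}
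=(\ad V_\q)(\pi_\h+w^{-1}\pi_\q)$. It follows that $\Xi$ satisfies the
equation of lemma \ref{lem:beta}, with $B=\ad V$ and
$$
A=\epsilon+\ad X-(\ad V_\q)\pi_\q,\qquad
A+B=\epsilon+\ad(X+V_\h)+(\ad V_\q)\pi_\h .
$$
The formula $\Xi=w^{-\ad X}\Ad(f_0^{-1})\,w^{-\epsilon}$ gives the
growth condition. It also shows that $w^{\str A}\Ber\Xi\to1$ at $0$,
which gives the required value of $\Ber\Xi$.

Finally, $A$ is block triangular for $\g=\h\oplus\q$, with diagonal
blocks $\ad X$ and $\frac12+\ad X$. The same holds for $A+B$, with
$X+V_\h$ in place of $X$. So lemma \ref{lem:beta} gives
(\ref{eq:jac}).
\end{proof}

We need a second, elementary, Jacobian. If
$c=g\,e^x\sigma(g)^{-1}$ with $x\in\h$, and $\xi=g^{-1}dg$, then
\begin{equation}\label{eq:dc}
c^{-1}dc=\Ad(\sigma g)\big(e^{-\ad x}\xi-\sigma\xi+e^{-x}d(e^x)\big).
\end{equation}

\begin{lemma}\label{lem:chart}
The map $c:\q\times\h\to G$, $c(y,x)=e^{y/2}e^xe^{y/2}$, is a formal
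diffeomorphism. Its Jacobian is $J_2(y)\,k(x)^2\,e^{-\lambda(x)/2}$.
\end{lemma}

\begin{proof}
Apply (\ref{eq:dc}) with $g=e^{y/2}$. Then $\Ber\Ad(\sigma g)=1$. The
$\q$-component of the parenthesis is
$$
\frac{1+e^{-\ad x}}2\ \frac{\sh(\ad y/2)}{\ad y/2}\,dy,
$$
and the coefficient of $dx$ in its $\h$-component is
$(1-e^{-\ad x})/\ad x$. We multiply the two Berezinians.
\end{proof}

\begin{remark}\label{rem:DP}
Let $J$ be the Jacobian of the exponential map $\q\to G/H$. For $x=0$
and $v=y\in\q$, we have $\phi=((1-z)/(1+z))^V$, whence $b=e^{y/2}$. By
(\ref{eq:conj}) and (\ref{eq:dc}), the left side of (\ref{eq:jac}) is
then $J(y/2)$. For $n>0$, the supertrace $\str_\g(\ad^ny)$ is $0$ if
$n$ is odd, and $2\str_\q(\ad^ny)$ if $n$ is even. So the right side
is $\gamma^+(y)=J_2(y)$. This is the formula $J=J_1$ of \cite{DP}.
\end{remark}

\section{The ghost centre.}

In this section $\q$ is purely odd.

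\subsection{The anticentre.}
By lemma \ref{lem:chart}, twisted conjugation identifies $G$ with
$G\times_HH$. Thus $U(\g)$, with the action $\ad'$, is induced from
the adjoint $\h$-module $U(\h)$, as in \cite{Go}. The map
$p\mapsto\beta(kp)$ is an isomorphism of $\h$-modules
$S(\h)\to U(\h)$. Proposition \ref{prop:ind} now shows that $\Gor$ is
a bijection from $S(\h)^\natural$ onto $\CA$.

The direct image of $2^{-q}J_1d$ by $y\mapsto2y$ is $J_2d$. Hence
\begin{equation}\label{eq:gorc}
\ad'(\bu)\beta(p)=c_*(J_2d\otimes p)\quad\text{for } p\in S(\h).
\end{equation}
For $p=1$ this is $\beta(J_2d)$. We also note that, for $u\in U(\g)$,
$z\in\CZ$ and $t\in\CA$, the definitions give
\begin{equation}\label{eq:slide}
(\ad'(\bu)u)\,z=\ad'(\bu)(uz),\qquad (\ad'(\bu)u)\,t=\ad(\bu)(ut).
\end{equation}

\subsection{Products with Gamma factors.}
For $\K=\CC$ we put
$$
\Duf^\pm(P)=\beta(\gamma^\pm P),\qquad
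\Gor^\pm(p)=\ad'(\bu)\beta(\kappa^\pm p).
$$

\begin{proposition}\label{prop:gamma}
Suppose that $\K=\CC$ and $\lambda=0$. Formulas (\ref{eq:one}) and
(\ref{eq:two}) hold for the pair $(\Duf^+,\Gor^+)$, and for the pair
$(\Duf^-,\Gor^-)$.
\end{proposition}

\begin{proof}
Passing to the complex conjugate symmetric pair exchanges the two
signs. So it is enough to prove (\ref{eq:one}) with the sign $-$ and
(\ref{eq:two}) with the sign $+$. In both cases we use corollary
\ref{cor:move} for $N=\h\times G$ and $\nu=dx\,dg$.

\emph{First formula.} Let $G$ act on the second factor of $N$ by
conjugation. Consider the maps from $\h\times\g$ to $N$ given by
$$
\Psi_1(x,v)=(x,e^v),\qquad\Psi_2(x,v)=(x,m(x,v)).
$$
By (\ref{eq:conj}) they satisfy the hypotheses of the corollary. By
theorem \ref{thm:jac},
$$
\frac{\Psi_2^*\nu}{\Psi_1^*\nu}
=\frac{\kappa^-(x+v_\h)}{\kappa^-(x)\,\gamma^-(v)} .
$$
The distribution
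$\kappa^-p\otimes\Duf^-(P)=\Psi_{1*}(\kappa^-p\otimes\gamma^-P)$ is
invariant. It is therefore equal to $\Psi_{2*}w$, where
$w=\kappa^-(x+v_\h)(p\otimes P)$. Take the direct image by
$(x,g)\mapsto e^xg$. By (\ref{eq:conj}) we obtain
$$
\beta(\kappa^-p)\Duf^-(P)=\big(b\,e^{x+v_\h}\sigma(b)^{-1}\big)_*w .
$$
We apply $\ad'(\bu)$ to both sides. By (\ref{eq:slide}), the left side
becomes $\Gor^-(p)\Duf^-(P)$. For $V=\h\times\g$ we have
$\str_V+\str_\q=2\lambda=0$ and $w\in S(V)^\natural$. So lemma
\ref{lem:average} allows us to remove $b$ from the right side, which
becomes
$$
\ad'(\bu)\,(e^{x+v_\h})_*w
=\ad'(\bu)\,\beta\big(\kappa^-(pP_\h)\big)=\Gor^-(pP_\h).
$$

\emph{Second formula.} Now let $G$ act on the second factor of $N$ by
twisted conjugation. For $(x_1,y,x_2)\in V=\h\times\q\times\h$, put
$v=x_1+y+x_2$ and
$$
\Psi_1=\big(x_1,\,c(y,x_2)\big),\qquad
\Psi_2=\big(x_1,\,e^{-x_1}m(-x_1,v)\big).
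$$
These two maps have the same linear part $(x_1,y+x_2)$. Since
$-x_1+v_\h=x_2$, formula (\ref{eq:conj}) gives
$\Psi_2=(b(-x_1,v)\,e^{-y/2})\cdot\Psi_1$. By theorem \ref{thm:jac}
and lemma \ref{lem:chart},
$$
\frac{\Psi_2^*\nu}{\Psi_1^*\nu}
=\frac{\gamma^+(v)\,\kappa^-(x_2)}{\kappa^-(-x_1)\,J_2(y)\,k(x_2)^2}
=\frac{\gamma^+(v)}{\kappa^+(x_1)\,J_2(y)\,\kappa^+(x_2)} .
$$
By (\ref{eq:gorc}), the invariant distribution
$\kappa^+p_1\otimes\Gor^+(p_2)$ is the direct image by $\Psi_1$ of
$\kappa^+p_1\otimes J_2d\otimes\kappa^+p_2$. It is therefore equal to
$\Psi_{2*}w$, where
$w=\gamma^+(v)(p_1\otimes d\otimes p_2)\in S(V)^\natural$. The direct
image by $(x_1,g)\mapsto e^{x_1}g$ gives
$$
\beta(\kappa^+p_1)\Gor^+(p_2)=\big(a\,e^va^{-1}\big)_*w,
\qquad a=a(-x_1,v).
$$
We apply $\ad(\bu)$, and use (\ref{eq:slide}) and lemma
\ref{lem:average} as before:
$$
\Gor^+(p_1)\Gor^+(p_2)=\ad(\bu)\,\beta\big(\gamma^+(p_1dp_2)\big).
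$$
Both $\beta$ and the multiplication by $\gamma^+$ commute with
$\ad(\bu)$, so this is (\ref{eq:two}).
\end{proof}

\subsection{The product formulas.}

\begin{proof}[Proof of theorem \ref{thm:ghost}]
It remains to prove (\ref{eq:one}) and (\ref{eq:two}). The data in
either formula are defined over a finitely generated field, which
embeds in $\CC$. So we may assume that $\K=\CC$.

We may also assume that $\lambda=0$. Indeed, let $\mathfrak k$ be a
Lie superalgebra acting on itself, with dual bases $(a_i)$ and
$(x^i)$. Since $[x,x]=0$ for the generic point $x$, the operator
$\sum\pm\rho(a_i)\circ x^i$ on functions has order zero. It is the
multiplication by $-\str_{\mathfrak k}(\ad x)$. By transposition, a
distribution of weight $\chi$ is killed by the linear function
$\chi+\str_{\mathfrak k}\circ\ad$. Taking $\mathfrak k=\g$ and
$\mathfrak k=\h$, we find that $\lambda$ kills $S(\g)^\g$ and
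$S(\h)^\natural$. These spaces are therefore contained in $S(\g')$,
where $\g'=\ker\lambda$. The ideal $\g'$ contains $\q$ and $[\g,\g]$.
So it has the same element $\bu$, and its functions $j$, $k$ and
$\lambda$ are the restrictions of those of $\g$. We replace $\g$ by
$\g'$.

On the space $S(\g)^\g\oplus S(\h)^\natural$, let $\vartheta$ be the
multiplication by $\frac12\log(\gamma^+/\gamma^-)$ on the first
summand, and by $\frac12\log(\kappa^+/\kappa^-)$ on the second. It is
locally nilpotent, and
$$
\Duf^\pm=\Duf\circ\,e^{\pm\vartheta},\qquad
\Gor^\pm=\Gor\circ\,e^{\pm\vartheta}.
$$
Fix one of the two formulas. Let $s\bullet s'$ be the bilinear
operation on its right side. Let $s*s'$ be the product in $U(\g)$,
transported by the bijections $\Duf$ and $\Gor$. Proposition
\ref{prop:gamma} says that
$$
e^{\pm\vartheta}s*e^{\pm\vartheta}s'=e^{\pm\vartheta}(s\bullet s').
$$
Comparing the two signs, we get
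$e^{t\vartheta}s\bullet e^{t\vartheta}s'=e^{t\vartheta}(s\bullet s')$
for $t=2$. This then holds for $t\in2\N$, and hence for all $t$, since
both sides are polynomials in $t$. Finally
$s*s'=e^\vartheta(e^{-\vartheta}s\bullet e^{-\vartheta}s')=s\bullet s'$.
\end{proof}

\begin{corollary}\label{cor:triple}
Let $\h=\g_\0$, and put
$\Delta=(-1)^{q(q-1)/2}\det\big(\frac12[e_i,e_l]\big)\in S(\g_\0)$.
For $p_1,p_2,p_3\in S(\g_\0)^\natural$ we have
$$
\Gor(p_1)\Gor(p_2)\Gor(p_3)=\Gor(\Delta\,p_1p_2p_3).
$$
\end{corollary}

\begin{proof}
Each $\ad e_i$ lowers the degree in $\g_\1$ by at most one. So only
the leading term $2^{-q}e_1\cdots e_q$ of $\bu$ contributes to
$(\ad(\bu)(pd))_\h$, and it gives $\Delta p$. Apply (\ref{eq:two}),
then (\ref{eq:one}).
\end{proof}

\section{Gorelik elements and the nilradical.}

In this section $\h=\g_\0$ and $\q=\g_\1$. We write $U=U(\g)$,
$U_0=U(\g_\0)$ and $n=q-r$. Ranks are taken for the left
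$U_0$-module structure. The algebra $U$ is free of finite rank, on
each side, over the Noetherian domain $U_0$. Thus a nonzero
$s\in U_0$ is regular in $U$, and $U/Us$ and $U/sU$ are torsion. This
is the Ore condition which defines $Q$.

\subsection{A Poisson ideal.}
Choose an extension $\K'$ of $\K$ which contains $\R$. Let $L$ be the
field of fractions of $\K'\otimes S(\g_\0)$. The exterior algebra
$\CO=L[e_1,\dots,e_q]$ is a localization of $\K'\otimes S(\g)$, so it
is a Poisson superalgebra. Let $\varepsilon:\CO\to L$ be the quotient
by the $e_i$, and put
$$
\CI=\{f\in\CO:\ \varepsilon(\ad(u)f)=0\text{ for all }u\in U\}.
$$
This is the largest $\g$-stable subspace of $\ker\varepsilon$. It is a
graded ideal, and therefore a Poisson ideal. A symmetric matrix of
rank $r$ has a nonzero principal minor of size $r$. We number the
basis so that $([e_i,e_l])_{i,l\leq r}$ is invertible over $L$.

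\begin{lemma}\label{lem:poisson}
There are odd elements $F_l\in L[e_1,\dots,e_r]$, for $r<l\leq q$,
such that the $\xi_l=e_l-F_l$ generate $\CI$. Moreover
$\{\CI,\CI\}\subset\CI^2$.
\end{lemma}

\begin{proof}
Let $\p$ be the span of $e_1,\dots,e_r$, and let
$\mathfrak r\subset L\otimes\g_\1$ be the kernel of the matrix
$([e_i,e_l])$. Extend the pairing
$\langle u,f\rangle=\varepsilon(\ad(u)f)$ to $u\in L\otimes U$ by
$L$-linearity. For $a\in\mathfrak r$, the map $\langle a,\cdot\rangle$
is an $\varepsilon$-derivation which vanishes on $\g$, so it is zero.
Hence $\langle\mathfrak r(L\otimes U),\CO\rangle=0$. Also
$\langle u_0u,f\rangle=\ad(u_0)\langle u,f\rangle$ for $u_0\in U_0$
and $u\in U$. By the Poincar\'e--Birkhoff--Witt theorem,
$$
L\otimes U=\mathfrak r\,(L\otimes U)+L\otimes U_0\,\beta(S(\p)).
$$
It follows that $\CI$ is the kernel of the map
$$
\psi:\CO\to\Hom(S(\p),L),\qquad \psi(f)(w)=\pm\langle\beta(w),f\rangle .
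$$
Since $\beta$ is a map of coalgebras, $\psi$ is a homomorphism into an
exterior algebra on $r$ generators over $L$. Restrict it to
$L[e_1,\dots,e_r]$, and filter both sides by the powers of the maximal
ideal. The graded map is the identity of $L$ in degree $0$. In degree
$1$ it is given, up to sign, by $([e_i,e_l])_{i,l\leq r}$. So the
restriction is bijective. Define $F_l$ by $\psi(F_l)=\psi(e_l)$. Then
$\CO$ is the exterior algebra on the $\xi_l$ over $L[e_1,\dots,e_r]$,
and the $\xi_l$ generate $\ker\psi$.

The bracket induces an $\CO/\CI$-bilinear and $\g$-invariant operation
on $\CI/\CI^2$, which is free with basis $(\xi_l)$. By invariance, its
structure constants generate a $\g$-stable ideal of $\CO/\CI$. They
are odd, since the $\xi_l$ are odd. So this ideal is killed by
$\varepsilon$, and it is zero by the maximality of $\CI$.
\end{proof}

In particular $\CI^{n+1}=0$ and
$\dim_L\CI^n=\dim_L\CO/\CI=2^r$.

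\subsection{Quantization of the ideal.}
We recall what we need of Kontsevich's formality theorem
\cite[\S\S 6, 8.1, 8.3]{Ko}. The case of superspaces is treated in the
appendix of \cite{CF}. The theorem associates to a Poisson bivector
$\pi$ on a vector superspace an associative product $\star_\pi$ with
the following properties.
\begin{enumerate}
\item[a)] We have
$f\star_\pi f'=ff'+\frac\hbar2\{f,f'\}+O(\hbar^2)$. The term in
$\hbar^s$ is a universal real linear combination of complete
contractions of partial derivatives of $f$, $f'$ and $s$ copies of
$\pi$.
\item[b)] If $\pi$, $f$ and $f'$ are linear, the commutator of $f$ and
$f'$ is $\hbar\{f,f'\}$.
\item[c)] Let $D$ be an even vector field. If
$\partial_t\pi_t=[D,\pi_t]$, then
$\partial_t\star_{\pi_t}=[D_t,\star_{\pi_t}]$ (Gerstenhaber bracket).
Here $D_t=D+O(\hbar)$ is a series of differential operators, whose
term in $\hbar^s$ is linear in $D$ and of degree $s$ in $\pi_t$.
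\end{enumerate}
Property c) expresses that the tangent map of the formality morphism
is a map of complexes. All these statements are identities between
polydifferential operators, so they apply to the localization $\CO$.

\begin{proposition}\label{prop:star}
There is a star product $\star$ on $\CO[[\hbar]]$, for the Poisson
bracket of $\CO$, with the following properties. We write
$\widehat Q=(\CO((\hbar)),\star)$ and $\widehat\CI_i=\CI^i((\hbar))$.
\begin{enumerate}
\item[i)] $\widehat\CI_i\star\widehat\CI_{i'}\subset\widehat\CI_{i+i'}$
for $i,i'\geq0$.
\item[ii)] There is a homomorphism $\iota:U\to\widehat Q$ with
$\hbar\,\iota(a)=a+O(\hbar)$ for $a\in\g$.
\item[iii)] For each character $\chi$ of $\g$, there is a
$\K'[[\hbar]]$-linear automorphism $\tau=\sigma+O(\hbar)$ of $\star$
such that $\tau\iota(a)=\iota(\sigma a)+\chi(a)$ for $a\in\g$.
\end{enumerate}
\end{proposition}

\begin{proof}
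Let $\pi_0$ be the linear Poisson structure of $\CO$. By b), the
product $\star_{\pi_0}$ satisfies ii), with $\iota(a)=a/\hbar$. The
affine substitution $a\mapsto\sigma a+\hbar\chi(a)$ preserves $\pi_0$.
By a) it preserves $\star_{\pi_0}$, which gives iii). It remains to
find an isomorphism $1+O(\hbar)$ from $\star_{\pi_0}$ to a product
which satisfies i).

Grade $\CO$ by the degree in $e_{r+1},\dots,e_q$. The even vector
field $D=\sum_{l>r}F_l\,\partial/\partial e_l$ has degree $-1$, so it
is nilpotent, and $e^D\xi_l=e_l$. Let $\pi_t$ be the image of $\pi_0$
by $e^{tD}$. It is a polynomial in $t$. For $\pi_1$, the ideal
$\CI'=(e_{r+1},\dots,e_q)$ satisfies $\{\CI',\CO\}\subset\CI'$ and
$\{\CI',\CI'\}\subset\CI'^2$, by lemma \ref{lem:poisson}. This means
that the bivector $\pi_1$ has no component of negative degree.
Contractions preserve the degree. So, by a), the product
$\star_{\pi_1}$ has no component of negative degree either. Its
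transport $\star$ by $e^{-D}$ therefore satisfies i).

By c), the solution of $\partial_tE_t=D_tE_t$, $E_0=1$, is an
isomorphism from $\star_{\pi_0}$ to $\star_{\pi_t}$. To see that it
exists, write $E_t=e^{tD}E'_t$. The equation becomes
$\partial_tE'_t=e^{-tD}(D_t-D)e^{tD}E'_t$. Its coefficient is
$O(\hbar)$, so it is solved order by order, by integrating polynomials
in $t$. The required isomorphism is $E'_1$.
\end{proof}

If $u\in U$ has degree $s$ and symbol $\gr u\in S^s(\g)$, then
\begin{equation}\label{eq:symbol}
\iota(u)=\hbar^{-s}\big(\gr u+O(\hbar)\big).
\end{equation}
So $\iota$ is injective, and it makes the nonzero elements of $U_0$
invertible. From now on we regard $Q$ as a subalgebra of
$\widehat Q$.

\begin{lemma}\label{lem:unit}
Let $M\subset\widehat Q$ be a graded $\K$-subspace, stable under
commutators with $\iota(\g)$. If $M$ contains no invertible element,
then $M\subset\widehat\CI_1$.
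\end{lemma}

\begin{proof}
Suppose that an element of $M$ has a nonzero image in
$(\CO/\CI)((\hbar))$, with leading coefficient $f$. By definition of
$\CI$, there is a $u\in U$ such that $\varepsilon(\ad(u)f)\neq0$. The
commutator with $\iota(a)$ is $\ad a+O(\hbar)$, and it preserves
$\widehat\CI_1$. So $M$ contains an element whose image has the
invertible leading coefficient $\ad(u)f$. This element is invertible
modulo the nilpotent ideal $\widehat\CI_1$, hence invertible.
\end{proof}

\subsection{Gorelik elements without unimodularity.}
The following lemma goes back to \cite{DDV}. We include a proof.

\begin{lemma}\label{lem:DDV}
The skew field of fractions of $U_0$ contains an element $z\neq0$ such
that $[a,z]=-\tr_{\g_\0}(\ad a)\,z$ for $a\in\g_\0$.
\end{lemma}

\begin{proof}
It is enough to find a rational function $p\neq0$ on $\g_\0^*$ of
weight $\tr_{\g_\0}\circ\ad$. Indeed, if $p=p_1/p_2$ in lowest terms,
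then $p_i$ divides $\ad(a)p_i$. So $p_1$ and $p_2$ are
semi-invariants, and we take $z=\beta(p_2)\beta(p_1)^{-1}$. The
condition on $p$ is linear, so we may assume that $\K$ is
algebraically closed.

Let $\pi$ be the Poisson bivector of $\g_\0^*$, of generic rank $2s$.
Let $\mathfrak l$ be the algebraic hull of $\ad\g_\0$. It consists of
derivations of $\g_\0$, which we regard as vector fields on
$\g_\0^*$. Choose $D_1,\dots,D_t\in\mathfrak l$ which form, over the
rational functions, a basis of the span of $\mathfrak l$ modulo the
span of $\ad\g_\0$. Since $[\mathfrak l,\ad\g_\0]\subset\ad\g_\0$, the
nonzero multivector $\pi^s\wedge D_1\wedge\dots\wedge D_t$ is
$\g_\0$-invariant. By Rosenlicht's theorem, there are invariant
rational functions $f_i$ whose differentials form a basis of the
annihilator of $\mathfrak l$. The contraction of our multivector with
a constant volume form is thus $p\,\bigwedge_idf_i$, with $p\neq0$.
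The function $p$ has the weight of the volume form, as required.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:nil} i)]
Take $z$ as in lemma \ref{lem:DDV}, and put $T=\ad'(\bu)z$. Let $M$ be
the space $Q$ with the action $\ad'+\lambda$. Then $z\in M^\natural$.
Since $\lambda$ vanishes on $\g_\1$, the element $\bu z$ of $M$ is
$T$. By proposition \ref{prop:ind}, we have $\ad'(a)T=-\lambda(a)T$.
For odd $a$, the operator $\hbar\ad'(a)$ on $\widehat Q$ is the
multiplication by $2a$, up to $O(\hbar)$. So the leading term of $T$
is $\hbar^{-q}d$ times that of $z$, and $T\neq0$.
\end{proof}

\subsection{The annihilator of a Gorelik element.}

\begin{proof}[Proof of theorem \ref{thm:nil} ii) and iii)]
We have $aT=\pm T(\sigma a+\chi(a))$ for $a\in\g$. Hence $UT=TU$, and
$\CN$ is a graded two-sided ideal.

\emph{We first show that $T\in\widehat\CI_n$.} Let $\tau$ be as in
proposition \ref{prop:star}. The homogeneous $f\in\CO[[\hbar]]$ such
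that
\begin{equation}\label{eq:normal}
f\star T=\pm\,T\star\tau(f)
\end{equation}
span a closed $\K'[[\hbar]]$-subalgebra. It contains $\hbar\,\iota(\g)$
and the inverses of its invertible even elements. So it maps onto
$\CO$, and (\ref{eq:normal}) holds for every homogeneous $f$. The
ideal $\tau(\widehat\CI_1)$ is nilpotent, so it lies in
$\widehat\CI_1$ by lemma \ref{lem:unit}. Thus
$\tau(\xi_l)\in-\xi_l+\hbar\,\CI[[\hbar]]$.

Let $i$ be the largest integer such that $T\in\widehat\CI_i$. Let
$t\in\CI^i/\CI^{i+1}$ be the leading coefficient of $T$ modulo
$\widehat\CI_{i+1}$. For $f=\xi_l$, the leading term of
(\ref{eq:normal}) modulo $\widehat\CI_{i+2}$ is $\xi_lt=-\xi_lt$. So
the nonzero element $t$ is killed by all the generators of the
exterior algebra $(\CO/\CI)[\xi_{r+1},\dots,\xi_q]$. This forces
$i=n$.

\emph{We deduce that $\CN$ is nilpotent.} Since
$\widehat\CI_{n+1}=0$, we have $U\cap\widehat\CI_1\subset\CN$. Since
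$T\neq0$, no element of $\CN$ is invertible in $\widehat Q$. By lemma
\ref{lem:unit} we obtain $\CN=U\cap\widehat\CI_1$, and hence
$\CN^{n+1}=0$.

\emph{We compute the rank.} Recall that the rank of a finitely
generated $U_0$-module is the rank over $S(\g_\0)$ of its graded
module, for any good filtration. Choose $s\neq0$ in $U_0$ with
$Ts\in U$. Then $U/\CN\simeq UTs\subset U\cap\widehat\CI_n$. In
particular $U/\CN$ is torsion free. By (\ref{eq:symbol}) we have
$\gr(UTs)\subset\CI^n$, so the rank of $U/\CN$ is at most $2^r$.

For the other inequality we use the filtration of \cite{Be}, in which
$\g_\0$ has degree $2$ and $\g_\1$ has degree $1$. After extension of
scalars to $L$, the graded algebra is the Clifford algebra of the
matrix $([e_i,e_l])$. This algebra has a unique maximal
$\Z/2\Z$-graded ideal, of codimension $2^r$. Any ideal $I$ of $U$,
graded or not, defines a $\Z/2\Z$-graded ideal in it, whose
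codimension is the rank of $U/I$. Therefore
\begin{equation}\label{eq:bell}
\text{either}\quad I\cap U_0\neq0,\quad\text{or}\quad
U/I\text{ has rank at least }2^r.
\end{equation}
Since $\CN\cap U_0=0$, the rank of $U/\CN$ is $2^r$. It follows that
$\gr\CN$, for the usual filtration, spans $\CI$ over $L$. Since
$\CI^n\neq0$, we get $\CN^n\neq0$.

\emph{Last, $\CN$ is prime.} Let $I$ be an ideal which strictly
contains $\CN$. As $U/\CN$ is torsion free, the rank of $U/I$ is less
than $2^r$. By (\ref{eq:bell}), $I$ contains a nonzero element of the
domain $U_0$. The product of two such ideals also contains one, so it
does not lie in $\CN$.
\end{proof}

\begin{corollary}
For a finite dimensional Lie superalgebra $\g$ over a field of
characteristic $0$, the following conditions are equivalent:
\begin{enumerate}
\item[i)] $U(\g)$ is prime;
\item[ii)] $U(\g)$ is semiprime;
\item[iii)] $\det([e_i,e_l])\neq0$ in $S(\g_\0)$.
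\end{enumerate}
If they fail, then $\CA\CA=0$.
\end{corollary}

\begin{proof}
By theorem \ref{thm:nil}, each condition is equivalent to $\CN=0$. The
preceding proof shows that $\CA\subset\widehat\CI_n$, which has square
zero if $n\geq1$.
\end{proof}

\begin{example}
For the Cartan type superalgebra $W(N)$, with $N\geq5$ odd, the
determinant is zero \cite{WPW}. Hence $U(W(N))$ is not semiprime. This
superalgebra does not satisfy (\ref{eq:unim}), by \cite{Go}.
\end{example}

\end{document}
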